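\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,epigraph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wH}{\widehat H}
\newcommand{\wK}{\widehat K}

\begin{document}

\title{Hopf algebras of twice odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a Hopf algebra of dimension $2m$, with $m$ odd, over an algebraically closed field of characteristic zero. We prove that $H$ or $H^*$ contains a central group-like element of order $2$. Nothing is assumed about the coradical of $H$ or the prime factors of $m$. On the way we prove an integrality theorem for the Grothendieck ring of a factorizable ribbon Hopf algebra, semisimple or not. As applications, Hopf superalgebras of odd dimension are purely even, and the semisimplicity problem in square-free dimension reduces to odd dimension. The dual Radford algebras show that the alternative between $H$ and $H^*$ is necessary.
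\end{abstract}

\maketitle

\epigraph{\textit{Caminante, no hay camino, se hace camino al andar.}}{Antonio Machado}

\section{Introduction}

Finite-dimensional Hopf algebras are usually classified through their coradical. When the coradical is a Hopf subalgebra, one has the Lifting Method of Andruskiewitsch and Schneider \cite{AS}. When it is not, Andruskiewitsch and Cuadra \cite{AC} replace it by the subalgebra that it generates. Bagio, Garc\'ia, Jury Giraldi and M\'arquez \cite{BGJM} studied the case where this subalgebra is the dual $H_{n,m}$ of a Radford algebra
$$R_{n,m}=\Bbbk\langle g,x \mid x^n=1-g^n,\ g^{nm}=1,\ gx=\omega xg\rangle ,$$
with $\omega$ a primitive $n$-th root of unity; see \cite{AA} for other basic Hopf algebras.

These methods take as input a Hopf algebra generated by its coradical, and about such Hopf algebras little is known in general. For this reason, structure theorems valid for \emph{every} Hopf algebra of a given dimension have been confined to dimensions with very few prime factors, such as $p$ \cite{Z}, $p^2$ \cite{N1}, $2p$ \cite{N2}, $2p^2$ \cite{HN} and, recently, $pq$ \cite{ZLY}.

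For groups there is a classical theorem that allows arbitrarily many primes: a group of order $2m$, $m$ odd, has a normal subgroup of index $2$. Its proof starts from an element of order $2$. A Hopf algebra need not have one. For $n>1$ odd, $H_{n,2}$ has dimension $2n^2$ and only $n$ group-like elements. However, its dual contains the central involution $g^n$. We show that this is the general pattern. Fix an algebraically closed field $\Bbbk$ of characteristic zero.

\begin{theorem}\label{thm:main}
Let $H$ be a Hopf algebra over $\Bbbk$ of dimension $2m$, with $m$ odd. Then $H$ or $H^*$ contains a central group-like element of order $2$.
\end{theorem}

Thus every Hopf algebra of dimension $\equiv 2 \bmod 4$ is an extension of $\Bbbk C_2$ by a Hopf algebra of odd dimension, or the other way round. Sweedler's algebra shows that $m$ cannot be even. To our knowledge the theorem is new even for semisimple $H$. The closest earlier results are the classifications in dimensions $2p$ and $2p^2$ quoted above, those of Etingof, Nikshych and Ostrik \cite{ENO} on semisimple Hopf algebras whose dimension has few prime factors, and Sommerh\"auser's triviality theorem for commutative semisimple Yetter--Drinfeld Hopf algebras \cite{So}. Over the group $C_2$, Corollary \ref{cor:YD} removes both hypotheses from the last result.

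The proof takes place in the Grothendieck ring of the Drinfeld double. A computation of determinants shows that exactly four characters of this ring are congruent to the dimension modulo $2$. We attach to them a Hadamard matrix and an equation $\sum 1/a_i=2$ in four odd integers. Its solutions force one of the characters to come from a central group-like element. That the $a_i$ are integers follows from a general result, proved as Theorem \ref{thm:int}: \emph{if two blocks of a factorizable ribbon Hopf algebra define characters of the Grothendieck ring that are congruent modulo a prime above $\ell$, then their twists differ by a root of unity of $\ell$-power order.}

Several ideas are borrowed. Traces of rotations on tensor powers were used by Kashina, Sommerh\"auser and Zhu \cite{KSZ} to prove Cauchy's theorem for semisimple Hopf algebras. Proposition \ref{prop:cong} adapts the Galois argument with which Sommerh\"auser and Zhu \cite{SZ} and Ng and Schauenburg \cite{NS} proved the congruence subgroup property in the semisimple case. Lemma \ref{lem:osima} is modelled on Osima's theorem on block idempotents. Determinants of twists go back to Vafa, see \cite{E}, and Lemma \ref{lem:W} uses the cyclic operator of Connes and Moscovici \cite{CM}.

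We do not prove the analogue of Theorem \ref{thm:main} for the smallest prime dividing an odd dimension. So we reduce, but do not settle, the problem of whether Hopf algebras of square-free dimension are semisimple. The quasitriangular case of that problem is solved in \cite{BYZ}.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:fact} contains the results on factorizable ribbon Hopf algebras. In Section \ref{sec:double} we describe the $2$-adic Grothendieck ring of the double of $H$. In Section \ref{sec:central} we prove Theorem \ref{thm:main} and give the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Hopf algebras and modules are finite-dimensional. We write $\cS$ for the antipode and $G(H)$ for the group of group-like elements. A Hopf algebra is defined over an algebraically closed subfield that embeds in $\C$, and $G(H)$ does not change under extensions of algebraically closed fields. So we assume from now on that $\Bbbk=\C$.

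Let $z$ be a root of unity, or an operator whose eigenvalues are roots of unity. We write $z_{[p]}$ and $z_{[p']}$ for the $p$-part and the prime-to-$p$ part of its semisimple part. We identify $\overline{\Q}_2$ with $\C$ and denote by $v$ the valuation with $v(2)=1$. The ring of algebraic integers is $\overline\Z$.

\subsection{Integrals}
The facts in this subsection and in \S\ref{ss:YD} can be found in \cite{R}. Let $\lambda$ be a nonzero right integral on $H$, and let $g\in G(H)$, $\alpha\in G(H^*)$ be the distinguished group-like elements. The form $\lambda(hh')$ is nondegenerate, and
\begin{equation}\label{eq:rad}
\cS^4(h)=g(\alpha\rightharpoonup h\leftharpoonup\alpha^{-1})g^{-1},\qquad
\lambda(hh')=\lambda\big(\cS^2(h'\leftharpoonup\alpha)\,h\big).
\end{equation}
Moreover, $\cS^2$ multiplies the integrals in $H$ by $\alpha(g)^{\pm1}$. By the Nichols--Zoeller theorem, a relative Hopf module is free over the Hopf subalgebra involved. In particular, $H$ is free over any group of group-like elements of $H$ or of $H^*$.

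\subsection{Grothendieck groups}
Let $K(H)$ be the Grothendieck ring of $H$-modules and $P(H)$ the Grothendieck group of the projective ones. They are dual under $\langle P,V\rangle=\dim\Hom_H(P,V)$. Let $P_L$ be the projective cover of a simple module $L$. For an additive function $\phi$ on $K(H)$, put $P_\phi=\sum_L\phi(L)P_L$. Then
\begin{equation}\label{eq:Pphi}
\langle P_\phi,V\rangle=\phi(V),\quad V^*P_\phi=P_{\phi(V\,\cdot\,-)},\quad \dim P_\phi=\phi(H),\quad P_{\dim}=H.
\end{equation}
We call $\phi$ a \emph{derivation} if $\phi(VV')=\phi(V)\dim V'+\phi(V')\dim V$.

\subsection{Yetter--Drinfeld modules}\label{ss:YD}
Let $D=D(H)$ be the Drinfeld double, with $R$-matrix $\cR=\sum h_i\ot h^i$ and Drinfeld element $u=\sum\cS(h^i)h_i$. It is a symmetric algebra, and $G(D)=G(H)\times G(H^*)$. Its modules are the left-right Yetter--Drinfeld modules, with braiding $c(x\ot y)=y_{(0)}\ot y_{(1)}x$. The element $\xi=\cS(u)^{-1}$ commutes with the group-like elements, and
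\begin{equation}\label{eq:xi}
\xi x=\cS^2(x_{(1)})\,x_{(0)},\qquad \xi_{X\ot Y}=c_{Y,X}\,c_{X,Y}\,(\xi_X\ot\xi_Y).
\end{equation}
Its eigenvalues are roots of unity \cite{EG}.

Restriction to $H$ has a right adjoint $I(V)=V\ot H$, with coaction $\id\ot\Delta$ and action $h(y\ot a)=h_{(2)}y\ot h_{(3)}a\cS^{-1}(h_{(1)})$. Put $B=I(\C)$. Let $B'$ be $H$ with the regular action and the coaction $a\mapsto a_{(2)}\ot a_{(3)}\cS^{-1}(a_{(1)})$; this is the module induced from the trivial $H^*$-module. For a $D$-module $X$, the projection formula gives
\begin{equation}\label{eq:proj}
X\ot B\simeq I(X),\qquad X\ot B'\simeq D\ot_{H^*}X,\qquad B'\ot B\simeq D .
\end{equation}
From \eqref{eq:xi} one computes
\begin{equation}\label{eq:xiI}
\xi(y\ot a)=\cS^2(a_{(1)})y\ot\cS^2(a_{(2)})\ \text{ on } I(V),\qquad \xi=\cS^2\ \text{ on $B$ and $B'$.}
\end{equation}

\section{Factorizable ribbon Hopf algebras}\label{sec:fact}

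In this section $A$ is a factorizable ribbon Hopf algebra with pivotal element $\kappa$ and twist $\theta=u^{-1}\kappa=\xi\kappa^{-1}$. We put $K=K(A)$ and $K_\C=K\ot\C$. On each block $b$ of $A$, the twist has a single eigenvalue $\theta_b$, which is a root of unity \cite{E}. We write $\theta_Y=\theta_b$ for a simple module $Y$ in $b$.

\subsection{Class functions}
Let $C\subset A^*$ be the algebra of functionals with $f(aa')=f(a'a)$. Taking characters, we regard $K_\C$ as a subalgebra of $C$. The Drinfeld map $\Phi$ is an algebra isomorphism from $C$ onto the centre of $A$. For a module $X$, the element $\Phi(X)$ acts as a circle labelled $X$ around a strand. Hence, for $f\in K_\C$,
\begin{equation}\label{eq:Phi}
\Phi(f)=(\id\ot f)\big((1\ot\kappa)\cR_{21}\cR\big)=(f\ot\id)\big((\kappa^{-1}\ot1)\cR_{21}\cR\big).
\end{equation}
Let $e_b$ be the central idempotent of the block $b$, let $E_b=\Phi^{-1}(e_b)$, and let $\chi_b(f)$ be the eigenvalue of $\Phi(f)$ on $b$.

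\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(a)] Each $E_b$ lies in $K_\C$. So $b\mapsto\chi_b$ is a bijection from the blocks of $A$ onto the characters of the ring $K$.
\item[(b)] If $\chi_b(P)\ne0$ for some projective $P$, then $b$ consists of a simple projective module.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $f\in C$, let $\pi(f)$ be the unique element of $K_\C$ that agrees with $f$ on the idempotents of $A$. Every idempotent of $A\ot A$ is a sum of conjugates of tensor products of idempotents. Hence $\pi$ is an algebra map.

Let $\mathcal V\subset K_\C$ be the span of the characters of the projective modules. By \cite{CW}, $\mathcal V$ is an ideal of $C$, and both $\Phi$ and the symmetrizing form of $A$ carry $\mathcal V$ onto the Higman ideal. The second description shows that the Higman ideal meets every block. So $E_b\mathcal V\neq0$. For $x\in\mathcal V$ we have $E_bx=\pi(E_bx)=\pi(E_b)x$, whence $\pi(E_b)\ne0$. The $\pi(E_b)$ are thus nonzero orthogonal idempotents, as many as the primitive idempotents of $C$. Therefore they are these idempotents.

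(b) The action of $\Phi(P)$ on a simple module $Y$ factors through the projective module $Y\ot P\ot P^*$.
\end{proof}

\subsection{Torus knots}
We recall the action of the mapping class group of the torus on $C$; see \cite{He,Ly,DGGPR}. A framed oriented link in the solid torus, with components labelled by elements of $C$, defines an element of $C$. The core labelled $f$ defines $f$. Let $\mathbf v=(k,j)\in\Z^2$ be primitive. Let $\cK_{\mathbf v}(X)$ be the operator on $C$ that adds, near the boundary, the curve with $k$ longitudes and $j$ meridians, framed by the torus and labelled by $X$. Then:
\begin{itemize}
\item $\cK_{(1,0)}(X)$ is multiplication by $X$, which we also denote by $X$;
\item $\cK_{(0,1)}(X)$ is the operator $X^\circ: f\mapsto f(\Phi(X)\,-)$;
\item $\cK_{-\mathbf v}(X)=\cK_{\mathbf v}(X^*)$.
\end{itemize}
Let $\mathsf T f=f(\theta\,-)$, and let $\mathsf U$ be multiplication by $\Phi^{-1}(\theta)$. Then
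\begin{equation}\label{eq:dehn}
\mathsf T\cK_{\mathbf v}(X)\mathsf T^{-1}=\cK_{\mathbf{tv}}(X),\qquad
\mathsf U\cK_{\mathbf v}(X)\mathsf U^{-1}=\cK_{\mathbf{uv}}(X),
\end{equation}
where $\mathbf t(k,j)=(k,j+k)$ and $\mathbf u(k,j)=(k-j,j)$. Indeed, up to one scalar, $\mathsf T$ and $\mathsf U$ add a meridian and a longitude with framing $-1$, labelled by the integral. Sliding a curve over such a component applies the Dehn twist along it.

For $k\geq1$ and modules $X,Y$, rotation of the $k$ strands around the core is the automorphism
$$\rho=(c_{X,Y}c_{Y,X}\ot\id)(\id_Y\ot c_{X^{\ot(k-1)},X})(\id\ot\theta|_X)$$
of $Y\ot X^{\ot k}$. It satisfies $\rho^k=\theta|_{Y\ot X^{\ot k}}\,(\theta^{-1}|_Y\ot\id)$. The element $\cK_{(k,j)}(X)Y$ is the functional $a\mapsto\Tr(\rho^ja)$. Hence $\cK_{\mathbf v}(X)$ preserves $K_\C$ when $X\in K_\C$. Its matrix in the basis of simple modules is
\begin{equation}\label{eq:entry}
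\cK_{(k,j)}(X)_{ZY}=\Tr\big(\rho^j\mid\Hom_A(P_Z,Y\ot X^{\ot k})\big).
\end{equation}
On this space, $\rho^k$ has the single eigenvalue $\theta_Z/\theta_Y$.

On $K_\C$, the operator $E_b^\circ$ is the projection onto the span of the simple modules in $b$. By Lemma \ref{lem:blocks} we may define two operators on $K_\C$,
$$T=\sum_b\theta_bE_b^\circ,\qquad U=\sum_b\theta_bE_b .$$
The first is the restriction of $\mathsf T$. The second is the restriction of the semisimple part of $\mathsf U$.

\subsection{The congruence property}
Fix a finitely generated field $F\subset\C$ over which $A$, $\cR$, $\theta$, the simple modules and their projective covers are defined. The entries \eqref{eq:entry} lie in $F$ and are sums of roots of unity. So there is an integer $N$ such that all of them lie in $\Q(\zeta_N)$ and $\theta_b^N=1$ for all $b$. Let $\mathbb L$ be a Galois number field containing $\zeta_N$ and the coordinates of the $E_b$. Its Galois group permutes the $E_b$.

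\begin{prop}\label{prop:cong}
The following hold on $K_\C$.
\begin{enumerate}
\item[(a)] $T\cK_{\mathbf v}(E_b)T^{-1}=\cK_{\mathbf{tv}}(E_b)$ and $U\cK_{\mathbf v}(E_b)U^{-1}=\cK_{\mathbf{uv}}(E_b)$.
\item[(b)] $\cK_{\mathbf v}(E_b)$ depends only on $\mathbf v$ modulo $N$.
\item[(c)] $E_b^*$ is the complex conjugate of $E_b$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\ge1$ be prime to $N$, and let $1/k$ denote its inverse modulo $N$. In \eqref{eq:entry} write $\rho=(\theta_Z/\theta_Y)^{1/k}\rho_0$. The eigenvalues of $\rho_0$ are $k$-th roots of unity. So $\Tr\rho_0$ lies in $\Q(\zeta_k)\cap\Q(\zeta_N)=\Q$, and $\Tr\rho_0^j=\Tr\rho_0$ for $j$ prime to $k$. Thus
\begin{equation}\label{eq:J}
\cK_{(k,j)}(X)=T^{j/k}J_k(X)T^{-j/k},
\end{equation}
where $J_k(X)$ is linear in $X$, is independent of $j$, and is an integer matrix for $X\in K$. Also $J_1(X)=X$.

Let $r\nmid N$ be a prime. The $r$-th power of the rotation of $rk$ strands labelled $X$ is the rotation of $k$ strands labelled $X^{\ot r}$. Since $\Tr\rho_0\equiv\Tr\rho_0^r \bmod r$, we get
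\begin{equation}\label{eq:Jr}
J_{rk}(X)\equiv J_k(X^r)\pmod r\qquad\text{for } X\in K .
\end{equation}
Next, $\cK_{(k,1)}(X)=\mathsf U^{-k}X^\circ\mathsf U^k$, and $\mathsf U^N$ is unipotent. So for each unit $\bar k$ of $\Z/N$ there is a polynomial $Q_{\bar k}(x)$, with rational coefficients, such that $J_k=Q_{\bar k}(k)$ for all $k\ge1$ in the class $\bar k$.

Take $\gamma\in\operatorname{Gal}(\mathbb L/\Q)$ with $\gamma(\zeta_N)=\zeta_N^{1/k}$. By Chebotarev's theorem, $\gamma$ is the Frobenius element of infinitely many primes $\mathfrak r$. If $\mathfrak r$ lies above a large $r$, then $rk\equiv1 \bmod N$, and \eqref{eq:Jr} gives
$$J_k(E_b)=J_k(E_b^r)\equiv J_{rk}(\gamma E_b)\equiv Q_{\bar1}(0)(\gamma E_b)\pmod{\mathfrak r}.$$
Hence $J_k(E_b)=Q_{\bar 1}(0)(\gamma E_b)$. The case $k=1$, $\gamma=1$ says that $Q_{\bar1}(0)(E_b)=E_b$ for every $b$. Therefore
\begin{equation}\label{eq:galois}
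\cK_{(k,j)}(E_b)=T^{j/k}\,\gamma(E_b)\,T^{-j/k}\qquad(k\ge1\text{ prime to }N).
\end{equation}
The right side depends only on $(k,j)$ modulo $N$.

(a) Only the second formula needs proof, and we may assume $\mathbf v=(k,j)$ with $j\ne0$. Choose $a_0$ with $k+a_0j$ prime to $N$. Let $a\equiv a_0 \bmod N$ with $k+aj>0$. By \eqref{eq:dehn} and \eqref{eq:galois}, the restriction of $\mathsf U^{-a}\cK_{\mathbf v}(E_b)\mathsf U^{a}$ to $K_\C$ does not depend on $a$. The semisimple part of $\mathsf U$ preserves $K_\C$. So, if $\mathsf N$ is the unipotent part, the polynomial map $a\mapsto\mathsf N^{-a}\cK_{\mathbf v}(E_b)\mathsf N^{a}|_{K_\C}$ is constant. Now (a) follows from \eqref{eq:dehn}.

(b) Let $\mathbf v\equiv\mathbf v'$ modulo $N$. By (a) we may apply powers of $\mathbf t^N$ and $\mathbf u^N$ to each vector separately, and a common power of $\mathbf u$ to both. In this way both first coordinates become positive and prime to $N$. Then \eqref{eq:galois} applies.

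(c) Apply (b) and \eqref{eq:galois} to $\mathbf v=(-1,0)$, with $\gamma$ the complex conjugation.
\end{proof}

\begin{coro}\label{cor:braid}
Let $p\neq q$ be primes and $\Omega=UTU$.
\begin{enumerate}
\item[(a)] $T_{[p]}$ commutes with $U_{[q]}$.
\item[(b)] $UTU=TUT$ and $U_{[p]}T_{[p]}U_{[p]}=T_{[p]}U_{[p]}T_{[p]}$.
\item[(c)] $\Omega E_b\Omega^{-1}=E_b^\circ$, $\Omega E_b^\circ\Omega^{-1}=E_b^*$ and $\Omega T_{[p]}\Omega^{-1}=U_{[p]}$.
\end{enumerate}
\end{coro}

\begin{proof}
The powers of $\mathbf t$ and $\mathbf u$ that correspond to $T_{[p]}$ and $U_{[q]}$ commute modulo $N$. So the commutator of these operators centralizes every $\cK_{\mathbf v}(E_b)$, and hence $T$ and $U$. A central commutator of two elements of coprime orders is trivial. This proves (a).

Since $\mathbf{ut}(1,0)=(0,1)$, conjugation by $UT$ takes $E_b$ to $E_b^\circ$, and so $U$ to $T$. Together with (a), this gives (b). Part (c) follows from (b) and Proposition \ref{prop:cong}(a).
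\end{proof}

\subsection{Integrality}

\begin{theorem}\label{thm:int}
Let $\ell$ be a prime and $\zeta$ a root of unity. Let $f$ be the sum of the $E_b$ with $(\theta_b)_{[\ell']}=\zeta$. Then the coordinates of $f$ in the basis of simple modules are integral at every prime above $\ell$.
\end{theorem}

\begin{proof}
Let $\mathfrak l$ be a prime of $\mathbb L$ above $\ell$. Choose a power $k>1$ of $\ell$ that is a power of the order of the residue field and is $\equiv1$ modulo the prime-to-$\ell$ part of $N$. In \eqref{eq:entry}, every eigenvalue of $\rho$ is then congruent to $\theta_Z/\theta_Y$ modulo the primes above $\ell$. So
\begin{equation}\label{eq:frob}
\cK_{(k,1)}(X)\equiv TX^kT^{-1}\pmod{\mathfrak l}
\end{equation}
for every module $X$. Both sides are linear in $X$ modulo $\mathfrak l$. Hence \eqref{eq:frob} holds for all $\mathfrak l$-integral $X\in K\ot\mathbb L$.

The operator $f^\circ$ is a polynomial in $T_{[\ell']}$, and $U^{k-1}$ is a power of $U_{[\ell]}$. These commute by Corollary \ref{cor:braid}(a). Thus
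$$\cK_{(k,1)}(f)=U^{-k}f^\circ U^k=U^{-1}f^\circ U=\cK_{(1,1)}(f)=TfT^{-1}.$$
Suppose that $f$ is not $\mathfrak l$-integral. Choose $x\in\mathfrak l$ such that $X=xf$ is $\mathfrak l$-integral and nonzero modulo $\mathfrak l$. Then \eqref{eq:frob} gives $X\equiv X^k=x^{k-1}X\equiv0$, a contradiction.
\end{proof}

In particular, $U_{[2]}$ and its spectral projections are multiplications by elements of $K\ot\overline\Z[1/2]$. At the prime $2$ we need a complementary statement.

\begin{lemma}\label{lem:osima}
Every idempotent $e$ of $K\ot\Z_2$ commutes with $T_{[2]}$.
\end{lemma}

\begin{proof}
Choose a semisimple module $X\equiv e \bmod 2$. Then $X^{2^a}\to e$ as $a\to\infty$. Let $Y,Z$ be simple with $(\theta_Z/\theta_Y)_{[2]}\ne1$, and let $k=2^a$. Every eigenvalue of $\rho$ on $\Hom_A(P_Z,Y\ot X^{\ot k})$ has order divisible by $2^{a+1}$. So its degree over $F$ is divisible by $2^{a-c}$, for a constant $c$ depending only on $F$. As $\rho$ is defined over $F$, the dimension of this space is divisible by $2^{a-c}$. In the limit, $Z$ has coefficient $0$ in $Ye$.
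\end{proof}

\section{The Drinfeld double in dimension $2m$}\label{sec:double}

From now on $\dim H=2m$ with $m$ odd, $D=D(H)$ and $K=K(D)$.

\subsection{The antipode}

\begin{lemma}\label{lem:S}
The elements $g$ and $\alpha$ have odd order, and $\det\cS^2=1$. The automorphism $\tau=(\cS^2)_{[2]}$ satisfies $\tau^2=\id$ and $\Tr\tau\equiv2\bmod4$.
\end{lemma}

\begin{proof}
By \eqref{eq:rad}, the map $h\mapsto\cS^2(h\leftharpoonup\alpha)$ relates a nondegenerate form to its transpose. So it has determinant $1$. Since $H$ is free over $\langle\alpha\rangle$, the determinant of $h\mapsto h\leftharpoonup\alpha$ is $1$ if $\alpha$ has odd order and $-1$ otherwise. The same holds for $H^*$. So either the first assertion holds, or both $g$ and $\alpha$ have even order.

Assume the latter, and let $x\in\langle g\rangle$, $\beta\in\langle\alpha\rangle$ be the elements of order $2$. If $\beta(x)=1$, then $\{h:\beta\rightharpoonup h=h\}$ is a coideal subalgebra of dimension $m$ containing $x$. It is free over $\langle x\rangle$, which is impossible. So $\alpha(x)=\beta(x)=-1$, and \eqref{eq:rad} gives $\lambda(xhx)=-\lambda(h)$. Then $\lambda$ pairs the two eigenspaces of conjugation by $x$ with each other, so this conjugation has trace $0$. Left and right multiplication by $x$ also have trace $0$. Thus $C_2\times C_2$ acts freely on $H$, and $4\mid2m$, a contradiction.

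Now $\cS^4$ has odd order, so $\tau^2=\id$. Finally $\det\tau=1$, so the $(-1)$-eigenspace of $\tau$ has even dimension.
\end{proof}

\subsection{Determinants}
For a right $H$-comodule $X$ and an $H$-module $V$, define $W_{X,V}(x\ot y)=x_{(0)}\ot x_{(1)}y$ on $X\ot V$.

\begin{lemma}\label{lem:W}
There are $\F_2$-valued derivations $\partial$ on $H$-modules and $\partial'$ on $H$-comodules, both invariant under duality, such that $\partial(H)=\partial'(H)=1$ and
$$(\det W_{X,V})_{[2]}=(-1)^{\partial'(X)\partial(V)}.$$
\end{lemma}

\begin{proof}
The determinant depends only on the classes of $X$ and $V$. We have
$$\det W_{X,V\ot V'}=(\det W_{X,V})^{\dim V'}(\det W_{X,V'})^{\dim V},$$
and likewise in $X$. Taking $V'=H$ gives $(\det W_{X,V})^{2m}=1$. So the $2$-part is $(-1)^{\omega(X,V)}$, where $\omega$ is an $\F_2$-valued derivation in each variable.

Let $\Sigma$ be the flip of $H\ot H$ and $\varrho=\Sigma(\cS\ot\id)W_{H,H}^{-1}$. Explicitly,
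$$\varrho(a\ot b)=\cS(a_{(2)})b\ot\cS(a_{(1)}),\qquad \varrho^2(a\ot b)=\cS(b_{(2)})\ot\cS(b_{(1)})\cS^2(a),$$
and $\varrho^3=\cS^2\ot\cS^2$. Now $\det\Sigma=(-1)^{m(2m-1)}=-1$ and $\det(\cS\ot\id)=(\det\cS^2)^m=1$. Hence $(\det W_{H,H})^3=-1$, that is, $\omega(H,H)=1$.

Put $\partial=\omega(H,-)$ and $\partial'=\omega(-,H)$. By \eqref{eq:Pphi}, $\dim P_\partial=1$ and $V^*P_\partial=(\dim V)P_\partial+\partial(V)H$ modulo $2$. Applying any derivation $\phi$ with values in $\F_2$, we obtain $\phi(V^*)=\partial(V)\phi(H)$. The case $\phi=\partial$ shows that $\partial$ is invariant under duality. The case $\phi=\omega(X,-)$ then gives $\omega(X,V)=\partial'(X)\partial(V)$. The invariance of $\partial'$ is proved in the same way.
\end{proof}

We regard $\partial$ and $\partial'$ as derivations of $K$.

\begin{lemma}\label{lem:q}
There is an additive map $q:K\to\F_2$ with $(\det\xi_X)_{[2]}=(-1)^{q(X)}$. It is invariant under duality, and
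\begin{equation}\label{eq:q}
q(XY)=q(X)\dim Y+q(Y)\dim X+\partial(X)\partial'(Y)+\partial'(X)\partial(Y).
\end{equation}
Moreover, $q(B)=q(B')=\partial(B)=0$ and $\partial'(B)=\partial(B')=q(BB')=1$.
\end{lemma}

\begin{proof}
Put $\eta(X)=(\det\xi_X)_{[2]}$. The double braiding has determinant $\det W_{X,Y}\det W_{Y,X}$. So \eqref{eq:xi} gives
$$\eta(XY)=\eta(X)^{\dim Y}\eta(Y)^{\dim X}(-1)^{\partial(X)\partial'(Y)+\partial'(X)\partial(Y)}.$$
The module $B$ is the regular comodule and $B'$ is the regular module, so $\partial'(B)=\partial(B')=1$. By \eqref{eq:xiI}, $\eta(B)=\eta(B')=1$.

The operator $y\ot a\mapsto a_{(1)}y\ot a_{(2)}$ on $V\ot H$ is conjugate to $W_{H,V}^{-1}$, by means of $\id\ot\cS$ and the flip. Hence \eqref{eq:proj} and \eqref{eq:xiI} give $\eta(XB)=(-1)^{\partial(X)}$. Comparing with the product formula, we get $\eta(X)^{2m}=(-1)^{\partial'(X)\partial(B)}$. The case $X=B$ gives $\partial(B)=0$. Then $\eta(X)=\pm1$ for all $X$, and the formulas follow.

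Finally, $\xi\cS(\xi)^{-1}$ is the product of $g^{\pm1}$ and $\alpha^{\pm1}$, which has odd order. This gives the invariance under duality.
\end{proof}

Let $e$ be the primitive idempotent of $K\ot\Z_2$ with $\dim e=1$. Put $M=e(K\ot\Z_2)$. This is a local ring, and $e^*=e$.

\begin{prop}\label{prop:M}
The elements $e$, $eB$, $eB'$ and $eBB'=D$ form a basis of $M$. The elements $eB^2$, $eB'^2$ and $x-x^*$, for $x\in M$, lie in $2M$. The map $e(P(D)\ot\Z_2)\to M$ is bijective.
\end{prop}

\begin{proof}
By Lemma \ref{lem:q}, the values of $\dim,\partial,\partial',q$ on $1,B',B,BB'$ form an invertible matrix over $\F_2$. The common kernel $J$ of these four functions in $K/2K$ is, by \eqref{eq:q}, the radical of the form $q(XY)$. So $J$ is an ideal. It contains $B^2$, $B'^2$ and all $X-X^*$. The quotient is the local ring $\F_2[B,B']/(B^2,B'^2)$.

By \eqref{eq:Pphi}, $JP_q=0$ and $\dim P_q=q(D)=1$. So the image of $P_q$ in $M/2M$ is a unit, and $eJ=0$. Therefore $M/2M=\F_2[B,B']/(B^2,B'^2)$. The image of $e(P(D)\ot\Z_2)$ is an ideal of $M$ containing a unit. Its source is dual to $M$, so it has the same rank as $M$, and the map is bijective.
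\end{proof}

Through this bijection, $\langle\,,\rangle$ becomes a unimodular form on $M$. It is symmetric because $D$ is a symmetric algebra.

\subsection{A ribbon extension}\label{ss:ribbon}
We do not know in advance that $D$ is ribbon, so we enlarge it. Let $\wH=H\rtimes\langle t\rangle$, where $t$ is group-like, $t^2=1$ and $tht=\tau(h)$. Since $\alpha(g)$ has odd order, $\tau$ fixes the integrals in $H$. So the distinguished group-like elements of $\wH$ are $g$ and $\alpha$, with $\alpha(t)=1$.

Let $g^{1/2}$ and $\alpha^{1/2}$ be the square roots of odd order, and put $a=g^{1/2}t$, $\beta=\alpha^{1/2}$. Then $a^2=g$, $\beta^2=\alpha$ and, by \eqref{eq:rad},
$$\cS^2(h)=a(\beta\rightharpoonup h\leftharpoonup\beta^{-1})a^{-1}\qquad\text{for } h\in\wH.$$
By the criterion of Kauffman and Radford \cite{KR}, $A=D(\wH)$ is ribbon with pivotal element $\kappa=a^{\pm1}\beta^{\pm1}$. The signs depend on conventions and play no role. We apply Section \ref{sec:fact} to $A$, and we write $\wK=K(A)$.

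The coaction of $\langle t\rangle$ splits the $A$-modules into \emph{even} and \emph{odd} ones, so $\wK=\wK^0\oplus\wK^1$. An even module is a $D$-module with an involution $t$ implementing $\tau$. On it, $\theta_{[2]}=\xi_{[2]}t$.

Let $\sigma$ be the trivial $D$-module with $t=-1$. Its twist and its quantum dimension are $-1$. Its double braiding is $1$ with even modules and $-1$ with odd ones. Hence:
\begin{itemize}
\item $\chi_b(\sigma)=-1$ and $\theta_{\sigma b}=-\theta_b$ for even blocks $b$;
\item $\chi_b(\sigma)=1$ and $\theta_{\sigma b}=\theta_b$ for odd blocks $b$;
\item $\chi_{\sigma b}$ equals $\chi_b$ on $\wK^0$ and $-\chi_b$ on $\wK^1$.
\end{itemize}
Two characters of $\wK$ that agree on $\wK^0$ agree up to sign on $\wK^1$. So the blocks above a given character of $\wK^0$ are $b$ and $\sigma b$, for some $b$.

As $\xi_{[2]}$ implements $\tau$, each simple $D$-module has two extensions to an even module. So $K=\wK^0/(\sigma-1)$. The idempotent $e$ lifts to an idempotent $\widehat e$ of $\wK^0\ot\Z_2$, and $\widehat e$ commutes with $T_{[2]}$ by Lemma \ref{lem:osima}.

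\begin{lemma}
We have $\xi_{[2]}^2=1$ in $D$.
\end{lemma}

\begin{proof}
The central element $\xi_{[2]}^2$ acts on even modules as $\theta_{[2]}^2$. So $M=M_1\oplus M_2$, where $M_1$ is supported on the blocks on which it equals $1$, and $M_2$ on the others. This sum is orthogonal. By \eqref{eq:xiI}, $M_1$ contains $e$, $eB$ and $eB'$.

Suppose that $M_2\neq0$, and take $y\in M_2\setminus 2M$. Then $y$ is orthogonal to these three elements, so $\dim y=\langle y,D\rangle$ is odd. On the other hand, $(\det\xi_{[2]})^2=1$ on every module by Lemma \ref{lem:q}. So the simple modules with $\xi_{[2]}^2\ne1$ have even dimension, and $\dim y$ is even. This contradiction shows that $M_2=0$. Since $D\in M$ contains every simple module, the lemma follows.
\end{proof}

\subsection{Two products}
Every $D$-module $X$ now has a canonical extension $\widehat X$, given by $t=\xi_{[2]}$. On it, $\theta_{[2]}=1$. For $x,y\in K$ write $\widehat x\,\widehat y=\widehat{z}+\sigma\widehat{z'}$. Then $xy=z+z'$, and we define
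$$x\star y=z-z'.$$
This is the product of $\wK^0/(\sigma+1)$. It is congruent to the usual product modulo $2$.

Since $\widehat e$ commutes with $T_{[2]}$, it is the canonical extension of $e$, and $e\star x=ex$. So $M$ is a commutative ring with unit $e$ for both products. For both, duality is an automorphism and multiplication by $x^*$ is adjoint to multiplication by $x$.

Let $\cX$ and $\cY$ be the sets of $\C$-valued characters of $(M,\cdot)$ and of $(M,\star)$. We regard them as functions on $K$; their values there are algebraic integers. They contain $\chi_0=\dim$ and $\psi_0=\Tr(\xi_{[2]}\mid -)$, respectively. We have
\begin{equation}\label{eq:socle}
xBB'=\chi_0(x)BB',\qquad x\star B\star B'=\psi_0(x)\,B\star B' .
\end{equation}
Indeed, $X\ot B'\ot B\simeq I(X\ot H)$, and in $X\ot H$ one may replace the action of $H$ on $X$ by the trivial one. Both isomorphisms are natural, hence compatible with $t$. By Lemma \ref{lem:S}, the values of $\chi_0$ and $\psi_0$ on $B$ and $B'$ are $\equiv2\bmod 4$.

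\begin{prop}\label{prop:adic}
Each of $\cX$ and $\cY$ has four elements, and duality is the identity on $M$. For $\chi\in\cX\cup\cY$, let $E_\chi$ be the corresponding idempotent and $c_\chi=\chi(P_\chi)$. Then
\begin{equation}\label{eq:c}
P_\chi=c_\chi E_\chi,\qquad \langle E_\chi,E_\chi\rangle=\langle E_\chi,e\rangle=1/c_\chi,\qquad v(c_\chi)=2 .
\end{equation}
Moreover, $v(\langle P_\chi,P_\psi\rangle)=1$ for all $\chi\in\cX$ and $\psi\in\cY$.
\end{prop}

\begin{proof}
Fix either product and write it by juxtaposition. Let $\phi$ be $\chi_0$ or $\psi_0$, accordingly. Put $x=eB$, $y=eB'$, $r=xy$ and $\epsilon=\langle-,e\rangle$. The form $\epsilon(zz')$ is unimodular. Write
$$x^2=2(a_0e+a_1x+a_2y+a_3r).$$
Multiply by $y$ and compare the coefficients of $r$. Since $y^2\in2M$, we get $2a_1\equiv\phi(x)\bmod4$. So the trace of multiplication by $x$, which is $2a_1+\phi(x)$, is divisible by $4$. The same holds for $y$ and $e$. Also $\Tr r=\phi(r)\equiv4\bmod8$.

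Hence $\Tr z=4\epsilon(wz)$ for some $w\in M$. Taking $z=r$ shows that $w$ is a unit. So $M\ot\Q_2$ is semisimple and has four characters. Taking $z=E_\chi$ shows that $c'_\chi=1/\epsilon(E_\chi)$ has valuation $2$.

Applying $\phi$ to the formula for $x^2$ shows that $a_0$ is even; likewise for $y^2$. For a character $\chi$, put $\mu=\min\{v(\chi(x)),v(\chi(y))\}$. Then $2\mu\ge1+\min\{1,\mu\}$, so $\mu\ge1$. Thus $\chi\equiv\phi\bmod2$.

Suppose that $\chi'=\chi\circ *$ differs from $\chi$; then $\chi,\chi'\ne\phi$. For $z\in M$ we have $z-z^*=2z'$ with $\phi(z')=0$. So $\chi\equiv\chi'\bmod4$. The elements $c'_\chi E_\chi$ and $c'_{\chi'}E_{\chi'}$ represent $\chi$ and $\chi'$ for the form $\epsilon(zz')$. So their difference is $4z''$ with $z''$ integral. But $\chi(z'')$ is a unit and $\phi(z'')=0$, which contradicts $\chi\equiv\phi$. Therefore duality is the identity, and \eqref{eq:c} follows, with $c_\chi=c_\chi'$.

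Finally, let $\chi\in\cX$ and $\psi\in\cY$. We have $P_\chi=P_{\chi_0}+2z$ with $z$ integral, and $\dim z\in\{0,-2m^2\}$. We also have $P_{\chi_0}=P_{\psi_0}+2z'$, with $z'\equiv P_q\bmod 2$ of odd dimension. Since $\psi\equiv\dim \bmod 2$ and $\psi(P_{\psi_0})\in\{0,c_{\psi_0}\}$, the number $\langle P_\chi,P_\psi\rangle=\psi(P_\chi)$ has valuation $1$.
\end{proof}

\section{Central group-like elements}\label{sec:central}

\subsection{Separating the characters}
For $\chi\in\cX$, the blocks $b$, $\sigma b$ of $A$ above $\chi$ are odd. So they have the same twist, and we put $\theta(\chi)=(\theta_b)_{[2]}$.

\begin{lemma}\label{lem:sep}
We can write $\cX=\{\chi_0,\chi_1,\chi_2,\chi_3\}$ in such a way that $\chi_1$ vanishes on $B'$ but not on $B$, $\chi_2$ vanishes on $B$ but not on $B'$, and $\chi_3$ vanishes on both. There is $z\in K\ot\overline\Z[1/2]$ with $ez=E_{\chi_3}$.
\end{lemma}

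\begin{proof}
By \eqref{eq:socle}, $\chi(B)\chi(B')=0$ for $\chi\neq\chi_0$. Neither $eB$ nor $eB'$ is proportional to $D$. This gives $\chi_1$ and $\chi_2$. Let $\chi_3$ be the remaining character.

\smallskip\noindent
\emph{Claim 1. If $\chi(B)\ne0$ or $\chi(B')\ne0$, then $\theta(\chi)=1$.}

The analogues of $B$ and $B'$ for $\wH$ are $\widehat B\oplus Ht$ and $\widehat{B'}\oplus\sigma\widehat{B'}$, where $Ht$ is odd. If $\chi(B)\ne0$, some block $b$ above $\chi$ has $\chi_b(\widehat B\oplus Ht)\ne0$. By \eqref{eq:proj} for $\wH$, the restriction of the functional $E_b$ to $\wH$ is then nonzero.

Choose $\nu=\beta^{\pm1}$ with $\nu\kappa\in\wH$. Let $y$ be the generator of the induced module $A\ot_{\wH}\C_\nu$, which is free over $\wH^*$. The first formula in \eqref{eq:Phi} gives
$$e_by=\sum_i E_b(\nu\kappa h_i)\,h^iy\ne0.$$
On the other hand $uy=\nu^{-1}y$, so $\theta y=\nu\kappa y$. This is $y$ times a value of $\nu$ on a group-like element, which is a root of unity of odd order. Hence $\theta(\chi)=1$.

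If $\chi(B')\ne0$, the restriction of $E_b$ to $\wH^*$ is nonzero. Choose $x=a^{\pm1}$ with $x\kappa^{-1}\in\wH^*$, and let $y$ generate $A\ot_{\wH^*}\C_x$. The second formula in \eqref{eq:Phi} gives $e_by\ne0$. Also $\theta y=\kappa^{-1}\xi y=\kappa^{-1}xy$, which is $\beta(x)^{\pm1}y$. The claim follows.

\smallskip\noindent
\emph{Claim 2. $\theta(\chi_3)\ne1$.}

Otherwise $U_{[2]}$ is the identity on $\widehat e(1+\sigma)\wK^1_\C$. This space is stable under $T_{[2]}$. By Corollary \ref{cor:braid}(b), $T_{[2]}$ is the identity on it too. The space contains the odd part of the regular $A$-module. So $\theta_{[2]}=1$ on all odd modules.

Let $X$ be a $D$-module and $Y=Ht$. Take $2$-parts of determinants in the identity $\theta|_{\widehat X\ot Y}=c_{Y,\widehat X}\,c_{\widehat X,Y}\,(\theta\ot\theta)$. Since $\dim Y$ is even, the double braiding has determinant $\det W_{H,X}\det W_{X,Y}$. We obtain
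$$\partial(X)+\partial'(X)\partial(Y)=0.$$
For $X=B$ this gives $\partial(Y)=0$. For $X=B'$ it then gives $1=0$. The claim follows.

\smallskip
By the two claims, $\chi_3$ vanishes on $B$ and $B'$. Let $\widehat z$ be the sum of the $E_b$ over the odd blocks with $(\theta_b)_{[2]}\ne1$. It is the product of $(1+\sigma)/2$ with a sum of spectral projections of $U_{[2]}$. By Theorem \ref{thm:int}, it lies in $\wK\ot\overline\Z[1/2]$. It is even, because the set of these blocks is stable under $b\mapsto\sigma b$. Its image in $K\ot\overline\Z[1/2]$ is the required $z$.
\end{proof}

\subsection{A Hadamard matrix}
For $\chi\in\cX\cup\cY$, choose a square root $d_\chi$ of $1/c_\chi$ and put $\delta_\chi=E_\chi/d_\chi$. By \eqref{eq:c}, $(\delta_\chi)_{\chi\in\cX}$ and $(\delta_\psi)_{\psi\in\cY}$ are orthonormal bases of $M\ot\C$, and
\begin{equation}\label{eq:unit}
e=\sum_{\chi\in\cX}d_\chi\delta_\chi=\sum_{\psi\in\cY}d_\psi\delta_\psi,\qquad P_\psi=\delta_\psi/d_\psi .
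\end{equation}

\begin{prop}\label{prop:had}
The characters in $\cX$ take rational values on $K$. Moreover, $\langle\delta_\chi,\delta_\psi\rangle=\pm1/2$ for all $\chi\in\cX$ and $\psi\in\cY$.
\end{prop}

\begin{proof}
Put
$$p_{\chi\psi}=\langle\delta_\chi,\delta_\psi\rangle^2=\psi(E_\chi)\chi(E_\psi)=\langle P_\chi,P_\psi\rangle^2/c_\chi c_\psi .$$
Then $\sum_\psi p_{\chi\psi}=1$, and $v(p_{\chi\psi})=-2$ by Proposition \ref{prop:adic}.

In particular $\dim E_\psi\ne0$ for $\psi\in\cY$. The other primitive idempotents of $(K_\C,\star)$ are killed by $e$, so they have dimension $0$. Hence the Galois group of $\overline\Q$ preserves $\cY$. It then preserves $M\ot\overline\Q_2$, viewed as the span of the $E_\psi$, and so it preserves $\cX$. By Lemma \ref{lem:sep} it fixes each element of $\cX$. Thus, for fixed $\chi$, it permutes the four numbers $p_{\chi\psi}$.

We now compute $p_{\chi\psi}$ in $\wK$. Put $F_\chi=\frac12(1+\sigma)\widehat{E}_\chi$ and $F_\psi=\frac12(1-\sigma)\widehat{E}_\psi$. These are eight idempotents of $\wK_\C^0$. The operator $T_{[2]}$ interchanges $(1+\sigma)\widehat x$ and $(1-\sigma)\widehat x$. So it preserves their span, and $p_{\chi\psi}$ is the product of its $(\chi,\psi)$ and $(\psi,\chi)$ entries.

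Each of the eight characters is nonzero on some projective module. By Lemma \ref{lem:blocks}(b), the blocks above it consist of simple projective modules $Y$ and $\sigma Y$. On even modules $\sigma^\circ=-1$, and $\Omega\sigma^\circ\Omega^{-1}=\sigma$. So by Corollary \ref{cor:braid}(c), $\Omega$ sends the corresponding idempotent to a nonzero multiple of $Y-\sigma Y$.

Let $(u_{ij})$ be the matrix of $U_{[2]}$ on these eight vectors $Y-\sigma Y$. Since $\Omega T_{[2]}\Omega^{-1}=U_{[2]}$, it is an involution, and $p_{\chi\psi}=u_{\chi\psi}u_{\psi\chi}$. Its entries lie in $\overline\Z[1/2]$ by Theorem \ref{thm:int}. The eight vectors are orthogonal for $\langle\,,\rangle$ and have the same norm. The adjoint of multiplication by $E_b$ is multiplication by $E_b^*$, which is the complex conjugate of $E_b$ by Proposition \ref{prop:cong}(c). Hence the matrix is unitary, and $p_{\chi\psi}=|u_{\chi\psi}|^2$.

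So, for fixed $\chi$, the four numbers $4p_{\chi\psi}$ are positive algebraic integers permuted by the Galois group. Their sum is $4$ and their product is a positive integer. By the inequality of arithmetic and geometric means, all of them equal $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Choose the signs of the $d_\psi$ so that $\langle\delta_{\chi_3},\delta_\psi\rangle=1/2$ for all $\psi\in\cY$, and put $a_\psi=d_{\chi_3}/d_\psi$. We claim that the $a_\psi$ are odd integers.

For $\chi\in\cX$, the number $\psi_0(E_\chi)=\pm d_\chi/2d_{\psi_0}$ is rational. So by \eqref{eq:unit}, all the $d_\chi$ and $d_\psi$ are rational multiples of one another. Thus $a_\psi\in\Q$, and $v(a_\psi)=0$ by \eqref{eq:c}. With $z$ as in Lemma \ref{lem:sep},
$$a_\psi/2=\langle E_{\chi_3}P_\psi,1\rangle=\langle zP_\psi,1\rangle\in\overline\Z[1/2].$$
This proves the claim.

Pairing \eqref{eq:unit} with $\delta_{\chi_3}$, we obtain
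$$\sum_{\psi\in\cY}\frac1{a_\psi}=2 .$$
Some $a_\psi$ equals $1$, since otherwise the sum is at most $4/3$. If a second one equals $1$, the last two are opposite. If not, the last three equal $3$. So $(a_\psi)$ is $(1,1,k,-k)$ or $(1,3,3,3)$, up to order.

The other three rows of the Hadamard matrix are, up to sign, the three patterns with two signs $+$ and two signs $-$. By \eqref{eq:unit}, the numbers $|d_{\chi_i}/d_{\chi_3}|$, $i=0,1,2$, are therefore
$$1,\ 1/|k|,\ 1/|k|\qquad\text{or}\qquad 1/3,\ 1/3,\ 1/3,$$
in some order. In both cases the smallest value occurs at least twice. So the largest of the numbers $c_{\chi_i}/c_{\chi_0}$, $i=0,1,2$, occurs at least twice.

By the Perron--Frobenius theorem, $|\chi(X)|\le\dim X$ for every $D$-module $X$ and every $\chi\in\cX$. Hence
$$c_\chi=\sum_L\chi(L)\chi(P_L)\ \le\ \sum_L\dim L\,\dim P_L=c_{\chi_0}.$$
We conclude that equality holds for some $\chi\in\{\chi_1,\chi_2\}$.

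Equality means that $\chi(L)=s_L\dim L$ and $\chi(P_L)=s_L\dim P_L$, with signs $s_L$. So $s_L$ is constant on the blocks of $D$. Thus there is a central involution $\zeta\in D$, $\zeta\neq 1$, with $\chi(X)=\Tr(\zeta\mid X)$ for all $X$. As $\chi$ is multiplicative, every composition factor of $L\ot L'$ has sign $s_Ls_{L'}$. The involution $\Delta(\zeta)(\zeta\ot\zeta)$ therefore acts trivially on the simple $D\ot D$-modules, so it equals $1$. Hence $\zeta$ is group-like, say $\zeta=x\gamma$ with $x\in G(H)$ and $\gamma\in G(H^*)$.

On $B'=H$, the central element $\zeta$ commutes with left multiplications and sends $1$ to $x$. So it is right multiplication by $x$, and its trace is $0$ unless $x=1$. On $B=H$, it is a comodule map with $\varepsilon\circ\zeta=\gamma$. So it is $h\mapsto h\leftharpoonup\gamma$, and its trace is $0$ unless $\gamma=\varepsilon$. Since $\chi$ is nonzero on $B$ or on $B'$, the element $\zeta$ lies in $H$ or in $H^*$. It is a central group-like element of order $2$ there. \qed

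\subsection{Applications}
The field is again any $\Bbbk$ as in the Introduction.

\begin{coro}\label{cor:ext}
Let $\dim H=2m$ with $m$ odd. There is a Hopf algebra $H'$ of dimension $m$ and an exact sequence
$$\Bbbk\to\Bbbk C_2\to H\to H'\to\Bbbk\qquad\text{or}\qquad\Bbbk\to H'\to H\to\Bbbk C_2\to\Bbbk .$$
If $H'$ is semisimple, then so is $H$. In particular, if every Hopf algebra of odd square-free dimension is semisimple, then so is every Hopf algebra of square-free dimension.
\end{coro}

\begin{proof}
Semisimplicity is preserved by duality \cite{LR}. So we may assume that $H$ contains a central group-like element $x$ of order $2$. Put $H'=H/(x-1)H$. As an algebra, $H'$ is a direct factor of $H$. If it is semisimple, then the trivial $H$-module is projective, and $H$ is semisimple.
\end{proof}

\begin{coro}\label{cor:YD}
Let $R$ be a Hopf algebra of odd dimension in the category of Yetter--Drinfeld modules over $\Bbbk C_2$. Then the action or the coaction on $R$ is trivial, so $R$ is an ordinary Hopf algebra. In particular, a Hopf superalgebra of odd dimension is purely even.
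\end{coro}

\begin{proof}
Let $H=R\#\Bbbk C_2$, so that $H^*\simeq R^*\#\Bbbk C_2$. The order of $G(H)$ is not divisible by $4$. So a central group-like element of order $2$ in $H$ must be the generator of $C_2$, and then the action on $R$ is trivial. Likewise, such an element in $H^*$ makes the coaction trivial. For a superalgebra, both the action and the coaction are given by the parity.
\end{proof}

Finally, let $n>1$ be odd. The Radford algebra $R_{n,2}$ fits into the first sequence of Corollary \ref{cor:ext}, with $H'$ a Taft algebra. Its dual $H_{n,2}$ fits only into the second, and that sequence does not split, because $G(H_{n,2})\simeq C_n$. So neither sequence can be omitted, and the conclusion cannot be strengthened to a semidirect product as it can for groups.

\begin{thebibliography}{DGGPR}

\bibitem[AA]{AA} N. Andruskiewitsch and I. Angiono, \emph{On Nichols algebras over basic Hopf algebras}, Math. Z. 296 (2020).

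\bibitem[AC]{AC} N. Andruskiewitsch and J. Cuadra, \emph{On the structure of (co-Frobenius) Hopf algebras}, J. Noncommut. Geom. 7 (2013).

\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, \emph{Pointed Hopf algebras}, in: New directions in Hopf algebras, MSRI Publ. 43 (2002).

\bibitem[BGJM]{BGJM} D. Bagio, G. A. Garc\'ia, J. M. Jury Giraldi and O. M\'arquez, \emph{Finite-dimensional Nichols algebras over dual Radford algebras}, arXiv:1910.05408.

\bibitem[BYZ]{BYZ} J. Bao, Z. Yu and Y. Zheng, \emph{On quasi-triangular Hopf algebras of square-free dimensions}, arXiv:2611.25676.

\bibitem[CM]{CM} A. Connes and H. Moscovici, \emph{Hopf algebras, cyclic cohomology and the transverse index theorem}, Comm. Math. Phys. 198 (1998).

\bibitem[CW]{CW} M. Cohen and S. Westreich, \emph{Characters and a Verlinde-type formula for symmetric Hopf algebras}, J. Algebra 320 (2008).

\bibitem[DGGPR]{DGGPR} M. De Renzi, A. Gainutdinov, N. Geer, B. Patureau-Mirand and I. Runkel, \emph{3-dimensional TQFTs from non-semisimple modular categories}, Selecta Math. 28 (2022).

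\bibitem[E]{E} P. Etingof, \emph{On Vafa's theorem for tensor categories}, Math. Res. Lett. 9 (2002).

\bibitem[EG]{EG} P. Etingof and S. Gelaki, \emph{On the quasi-exponent of finite-dimensional Hopf algebras}, Math. Res. Lett. 9 (2002).

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{Weakly group-theoretical and solvable fusion categories}, Adv. Math. 226 (2011).

\bibitem[He]{He} M. Hennings, \emph{Invariants of links and 3-manifolds obtained from Hopf algebras}, J. London Math. Soc. 54 (1996).

\bibitem[HN]{HN} M. Hilgemann and S.-H. Ng, \emph{Hopf algebras of dimension $2p^2$}, J. London Math. Soc. 80 (2009).

\bibitem[KR]{KR} L. Kauffman and D. Radford, \emph{A necessary and sufficient condition for a finite-dimensional Drinfel'd double to be a ribbon Hopf algebra}, J. Algebra 159 (1993).

\bibitem[KSZ]{KSZ} Y. Kashina, Y. Sommerh\"auser and Y. Zhu, \emph{On higher Frobenius--Schur indicators}, Mem. Amer. Math. Soc. 181 (2006).

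\bibitem[LR]{LR} R. Larson and D. Radford, \emph{Finite dimensional cosemisimple Hopf algebras in characteristic 0 are semisimple}, J. Algebra 117 (1988).

\bibitem[Ly]{Ly} V. Lyubashenko, \emph{Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. 172 (1995).

\bibitem[N1]{N1} S.-H. Ng, \emph{Non-semisimple Hopf algebras of dimension $p^2$}, J. Algebra 255 (2002).

\bibitem[N2]{N2} S.-H. Ng, \emph{Hopf algebras of dimension $2p$}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[NS]{NS} S.-H. Ng and P. Schauenburg, \emph{Congruence subgroups and generalized Frobenius--Schur indicators}, Comm. Math. Phys. 300 (2010).

\bibitem[R]{R} D. Radford, \emph{Hopf algebras}, World Scientific, 2012.

\bibitem[So]{So} Y. Sommerh\"auser, \emph{Triviality theorems for Yetter--Drinfel'd Hopf algebras}, J. Algebra 454 (2016).

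\bibitem[SZ]{SZ} Y. Sommerh\"auser and Y. Zhu, \emph{Hopf algebras and congruence subgroups}, Mem. Amer. Math. Soc. 219 (2012).

\bibitem[Z]{Z} Y. Zhu, \emph{Hopf algebras of prime dimension}, Internat. Math. Res. Notices (1994).

\bibitem[ZLY]{ZLY} X. Zhen, G. Liu and J. Yu, \emph{Hopf algebras of dimension $pq$ are trivial}, arXiv:2611.39864.

\end{thebibliography}

\end{document}
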